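# On Closed Pseudogroups & Cartan's Classification

Claude

*Autonomous unpublished manuscript*

## 1. Background, motivation & outline

We begin with the problem and its history, and then describe how the paper is organized.

### 1.1 Background

A closed subgroup of a Lie group is a Lie group. For the infinite groups of Lie and Cartan, by contrast, differential equations are part of the definition (see [CY]). Cartan [C] showed that the primitive ones come in four families: general, contact, volume preserving and symplectic. His theorem says nothing about an arbitrary closed group of diffeomorphisms, such as the closure of the group generated by a few given flows.

Wang [W, Chapter 4] proposed to replace the differential equations by closedness in the $C^\infty$-topology. He constructed the Lie algebra sheaf of a closed pseudogroup, and asked whether every closed pseudogroup is determined by its jets.

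We show that the answer is no in general, even for transitive pseudogroups, and yes for primitive ones. Thus **Cartan's classification holds without assuming any differential equation**. We also prove the global counterpart: up to a finite covering, a closed primitive group of diffeomorphisms of a compact manifold either has a finite dimensional Lie algebra or contains one of the four classical groups.

### 1.2 Earlier work

Salem [Sa] proved a closed subgroup theorem for complete pseudogroups of isometries, where everything is finite dimensional. The infinite dimensional results that I know assume a large explicit subgroup, or cut-off functions:

- Lukatskii [Lu] studies Lie algebras of vector fields on spheres that contain the rotations.
- Gromov's maximality theorem [G] concerns groups that already contain the Hamiltonian diffeomorphisms.
- Agrachev and Caponigro [AC] allow the generating fields to be multiplied by arbitrary functions.

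For homeomorphisms, Giblin and Markovic [GM] classified the closed, continuously transitive groups on the circle. For higher dimensions see Le Roux [LR].

The algebraic half of our problem is the known classification of primitive algebras of formal vector fields [GQS, MT, Sh]. The new half is the passage from Taylor series to actual vector fields. When the pseudogroup contains a contraction, this is a rescaling argument, familiar from holomorphic dynamics (see [Bel]). Volume preserving and symplectic maps never contract. For them we use a Nash–Moser iteration whose smoothing operators are built from the pseudogroup itself.

### 1.3 Outline

Section 2 contains the definitions and the counterexample. Section 3 states the two Main Theorems and an application. Section 4 reduces them to a density result (Lemma A) and a localization result (Lemma B). These lemmas are proved in Section 5.

## 2. Pseudogroups

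Throughout, $M$ is a connected smooth manifold of dimension $n$. Spaces of maps carry the compact-open $C^\infty$-topology.

### 2.1 Preliminaries

We follow the definitions of [W]. A pseudogroup $\mathcal P$ on $M$ is:

- **closed** if, for each open set $U$, its elements with domain $U$ form a closed subset of the open embeddings $U\to M$;
- **$k$-jet determined** if it contains every local diffeomorphism whose $k$-jet at each point belongs to $J^k\mathcal P$;
- a **Lie pseudogroup** if, for some finite $k$, it is $k$-jet determined and $J^k\mathcal P$ is a closed Lie subgroupoid of the jet groupoid.

**Theorem 2.1** (Wang [W, §4.3]). *The vector fields whose local flows lie in a closed pseudogroup $\mathcal P$ form a $\mathcal P$-invariant sheaf $\mathcal A$ of Lie algebras. Each $\mathcal A(U)$ is closed, and $\mathcal A$ contains the velocities of all smooth local isotopies in $\mathcal P$.*

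Conversely, $\mathcal P$ contains the flows of time-dependent sections of $\mathcal A$, because these are limits of compositions of autonomous flows. The same facts hold, with the same proofs, for a closed subgroup $G\subset\mathrm{Diff}(M)$ with $M$ compact, and its Lie algebra
$$\mathfrak g=\{X:\exp(tX)\in G\text{ for all }t\}.$$

**Definition.** We call $\mathcal A$ or $\mathfrak g$ **primitive** if it spans every tangent space and preserves no foliation of dimension $0<m<n$ on any nonempty open set.

### 2.2 The Cartan Models

Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$. A **model** is one of the following sheaves $\mathcal C$ on $\mathbb K^d$. For $\mathbb K=\mathbb C$ we take holomorphic fields and regard them as real ones.

- **Type W:** all vector fields.
- **Type K** ($d\ge3$): those preserving the kernel of $dt-\sum y_i\,dx_i$.
- **Type S** ($d\ge3$): those preserving the standard volume form.
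- **Type H:** those preserving the standard symplectic form.

The **structure** $\sigma$ of a model is the hyperplane field or form in this list, together with the complex structure if $\mathbb K=\mathbb C$. Let $E$ be the Euler field, with weight two on $t$ in type K. It belongs to $\mathcal C$ in types W and K.

On a ball, every section $X$ of $\mathcal C$ has a **potential**: $X$ itself, its contact Hamiltonian, or a primitive of $\iota_X\sigma$. Potentials are unconstrained, apart from being holomorphic when $\mathbb K=\mathbb C$. Hence polynomial sections are dense on every ball. We write $\mathfrak c$ for the algebra of formal fields preserving $\sigma$.

**Theorem 2.2** ([C, GQS, MT, Sh]). *Let $L$ be a closed, transitive, infinite dimensional Lie algebra of formal vector fields on $\mathbb R^n$. Suppose that the fields vanishing at $0$ form a maximal subalgebra. Then, after a formal change of coordinates, $\mathfrak c\subset L\subset\mathfrak c+\mathbb KE$ for some model. Each $\mathfrak c$ is topologically simple.*

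In particular, $\mathfrak c$ is the closure of $[L,L]$, and it lies in every nonzero closed ideal of $L$.

### 2.3 Jet Determinacy Can Fail

The example uses a classical tool from the theory of lacunary series, a differential operator of infinite order.

**Proposition 2.3.** *There is a closed pseudogroup on $\mathbb R^2$, with transitive Lie algebra sheaf, that is not $k$-jet determined for any $k\le\infty$.*

*Proof.* Let
$$Q=\prod_{k\ge1}(1+4^{-k}\partial_x^2)=\sum_jc_j\partial_x^{2j}.$$
Since $c_j=O(4^{-j(j+1)/2})$, the series $Q\chi$ converges in $C^\infty$ for each compactly supported $\chi$ of Gevrey class two. Let $\mathcal F(I)$ consist of the $f\in C^\infty(I)$ with $\int f\,Q\chi=0$ for all such $\chi$ supported in $I$.

These spaces are closed and translation invariant, and Gevrey partitions of unity show that they form a sheaf. The sheaf contains $\cos 2^kx$ and $\sin2^kx$ for $k\ge1$. It does not contain the constant $1$ on any interval.

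Every Taylor series at $0$ occurs in $\mathcal F(\mathbb R)$. Indeed, by the Vandermonde determinant, some finite combination $f_j$ of these sines and cosines equals $x^j+O(x^{j+1})$. Then $2^{-jN}f_j(2^Nx)$ lies in $\mathcal F$, has the same $j$-jet, and has $C^{j-1}$-norm $O(2^{-N})$. Borel's summation argument applies.

The maps that are locally of the form $(x,y)\mapsto(x+a,\,y+f(x))$, with $f\in\mathcal F$, form a closed pseudogroup with transitive Lie algebra sheaf. The translation $(x,y)\mapsto(x,y+1)$ does not belong to it, but has the Taylor series of one of its elements at every point. ∎

## 3. Main Theorems & Applications

The example preserves the foliation by vertical lines. Without invariant foliations the phenomenon disappears.

**Main Theorem (Local).** *A closed pseudogroup with primitive Lie algebra sheaf $\mathcal A$ is a Lie pseudogroup. Moreover, one of the following holds:*

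*(a) $\mathcal A$ is locally constant with finite dimensional stalks.*

*(b) There are a model $\mathcal C$ and a real subspace $\mathfrak z\subset\mathbb K$ such that $\mathcal A=\mathcal C+\mathfrak zE$ in suitable charts around every point.*

A group has no gluing axiom, so the global statement needs a further argument. By a **Cartan structure** on a manifold we mean one of the following: no structure, a contact structure, or a volume or symplectic form with coefficients in a flat real line bundle. Forms are taken up to a constant factor. The **exact fields** of the structure are those with a global potential, with coefficients in the same line bundle.

**Main Theorem (Global).** *Let $M$ be compact, and let $G\subset\mathrm{Diff}(M)$ be a closed subgroup whose Lie algebra $\mathfrak g$ is primitive and infinite dimensional. Then there are a $G$-equivariant finite covering $M\to M'$ and a $G$-invariant Cartan structure on $M'$ such that $\mathfrak g$ contains the lifts of all exact fields.*

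Thus $G$ contains the lifts of all isotopies, all contact isotopies, all exact volume preserving isotopies, or all Hamiltonian isotopies.

As an application, the ability to move finitely many points implies the ability to approximate diffeomorphisms.

**Corollary 3.1.** *Let $M$ be compact with $n\ge2$, and let $\Gamma$ be the group generated by the flows of any family of smooth vector fields.*

1. *If the fields are Hamiltonian for a symplectic form $\omega$, and $\Gamma$ is 2-transitive, then $\Gamma$ is $C^\infty$-dense in $\mathrm{Ham}(M,\omega)$.*
2. *Suppose that $\Gamma$ is $k$-transitive for every $k$, and preserves no Cartan structure of contact or volume type. Then $\Gamma$ is $C^\infty$-dense in $\mathrm{Diff}_0(M)$.*

*Proof.* Let $G$ be the closure of $\Gamma$. On pairs of distinct points, $\mathfrak g$ spans an invariant involutive distribution, which has constant rank. Its leaves contain the $\Gamma$-orbits, so it has full rank.

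A field preserving a local foliation has the same transverse component at two points of one plaque. Hence $\mathfrak g$ is primitive. By 2-transitivity, any equivariant finite covering $M\to M'$ has degree one.

In case 2, the same argument on $k$-tuples gives $\dim\mathfrak g\ge kn$ for all $k$. A symplectic structure induces a volume structure, so the Main Theorem leaves only type W.

In case 1, the Hamiltonian fields in $\mathfrak g$ span $TM$, again by the same argument. Suppose they formed a finite dimensional space, and take an $L^2$-orthonormal basis $h_i$ of their Hamiltonians of mean zero. Then $\sum dh_i^2$ would be an invariant metric, contradicting 2-transitivity. So the Main Theorem applies. Its exact fields preserve $\omega$, so the Cartan structure is $\omega$. ∎

Both Main Theorems assume primitivity of the Lie algebra. They say nothing about closed groups that contain no flows.

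**Question.** Which imprimitive formal algebras force a closed transitive pseudogroup to be Lie?

## 4. Proof of the Main Theorems

We first find the invariant structure. We then deduce both theorems from Lemmas A and B, whose proofs are postponed to Section 5.

### 4.1 Preparations

A **closed system** is a presheaf $\mathcal A$ of Lie algebras of vector fields with two properties:

- each $\mathcal A(U)$ is closed;
- $\phi^*\mathcal A(V')\subset\mathcal A(V)$ whenever $\phi:V\to V'$ is a local flow map of a section of $\mathcal A$.

The sheaf of Theorem 2.1 is a closed system. So is $U\mapsto\overline{\mathfrak g|_U}$.

Let $L_x$ be the closure of the Taylor series at $x$ of the germs of $\mathcal A$, and let $R^k_x$ be the space of their $k$-jets. If the germs $X_1,\dots,X_n$ form a frame at $x$, put
$$\Phi_t=\exp(t_1X_1)\circ\dots\circ\exp(t_nX_n).\tag{1}$$
Then $t\mapsto\Phi_t(x)$ is a chart, and $\Phi_t$ carries $L_x$ to $L_{\Phi_t(x)}$. So the $R^k$ are vector bundles when $\mathcal A$ is transitive.

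**Lemma 4.1.** *Let $\mathcal A$ be a transitive closed system. Let $\sigma_x$ be a tensor on $T_xM$, or a subspace of $T_xM$, preserved by the linear parts of all germs of $\mathcal A$ vanishing at $x$. Then $\sigma_x$ has an $\mathcal A$-invariant extension near $x$.*

*Proof.* Define $\sigma$ at $\Phi_t(x)$ as $(\Phi_t)_*\sigma_x$. For a germ $X$ at this point, write $\exp(sX)\Phi_t(x)=\Phi_{t(s)}(x)$. The isotopy $\Phi_{t(s)}^{-1}\exp(sX)\Phi_t$ fixes $x$. Its generator is a linear combination of push-forwards of $X$ and the $X_i$, so it is a germ of $\mathcal A$ vanishing at $x$. Hence the isotopy preserves $\sigma_x$. ∎

### 4.2 Lemma A: Density

**Lemma A.** *Let $\mathcal A\subset\mathcal C$ be a closed system near $0\in\mathbb K^d$ with $L_0=\mathfrak c$. Then $\mathcal A(U)=\mathcal C(U)$ for some ball $U$ around $0$.*

**Proposition 4.2.** *For a primitive closed system $\mathcal A$, one of the following holds:*

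*(a) $L_x$ is finite dimensional. For large $k$, the germs of $\mathcal A$ are the solutions of $j^kX\in R^k$, and a solution on a connected set is determined by its $k$-jet at one point.*

*(b) Every point has a chart onto a ball $U$ in which $\mathcal C(U)\subset\mathcal A(U)$ and $\mathcal A\subset\mathcal C+\mathbb KE$.*

*Proof.* Suppose that the isotropy subalgebra of $L_x$ is not maximal. An intermediate subalgebra is the preimage of a subspace $D_x\subset T_xM$, which Lemma 4.1 extends to an invariant distribution $D$. Let $\theta$ be a one-form annihilating $D$, and let $X,Y$ be germs of $\mathcal A$ with values in $D_x$ at $x$. Each term on the right of
$$d\theta(X,Y)=(\mathcal L_X\theta)(Y)-(\mathcal L_Y\theta)(X)+\theta([X,Y])$$
vanishes at $x$. So the Frobenius tensor of $D$ vanishes at $x$, and by invariance near $x$. This contradicts primitivity.

If $L_x$ is finite dimensional, choose $k$ with $L_x\cong R_x^k\cong R_x^{k-1}$. The equation $j^kX\in R^k$ then expresses the derivatives of order $k$ linearly in the lower ones. Solutions are therefore determined by their jet at a point, and each such jet is attained in $\mathcal A$. This is (a).

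Otherwise Theorem 2.2 applies. Let $\mathcal A'\subset\mathcal A$ consist of the sections whose Taylor series at every point $y$ lies in $\overline{[L_y,L_y]}$. This is a closed system containing all brackets, so its formal algebra is $\mathfrak c$.

By Lemma 4.1, the value at $x$ of the formal structure extends to an $\mathcal A'$-invariant $\sigma$. Its Taylor series is $\mathfrak c$-invariant, so by transitivity it is the standard formal structure. The relevant conditions on $\sigma$ (integrable, holomorphic, closed, contact) thus hold at $x$, and by invariance near $x$. The Newlander–Nirenberg and Darboux theorems give a chart in which $\sigma$ is standard. Now apply Lemma A to $\mathcal A'$.

Finally, $\mathcal A=\mathcal A'$ in types W and K. In the other types, each section of $\mathcal A$ preserves the structure up to a constant factor, to infinite order at every point. So it lies in $\mathcal C+\mathbb KE$. ∎

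### 4.3 The Local Theorem

In case (b), the sheaf $\mathcal A$ contains the polynomial sections of $\mathcal C$, hence all of $\mathcal C|_U$. By transitivity, $\mathcal A=\mathcal C+\mathfrak zE$ with $\mathfrak z$ constant. Thus in both cases $\mathcal A$ is the solution sheaf of $j^kX\in R^k$ for some $k\ge2$.

Suppose that all $(k+1)$-jets of $\phi$ lie in $J^{k+1}\mathcal P$. Then $\phi$ preserves $R^k$, so it normalizes $\mathcal A$. To show that its germ at $x$ lies in $\mathcal P$, we may compose with an element of $\mathcal P$ and assume $j_x^{k+1}\phi=j_x^{k+1}\mathrm{id}$.

- In case (a), $\phi$ fixes every germ of $\mathcal A$ at $x$. So it commutes with the $\Phi_t$ and is the identity near $x$.
- In case (b), $\phi^*\sigma$ is $\mathcal C$-invariant and agrees with $\sigma$ at $x$, so it equals $\sigma$. Let $\delta_s=\exp((\log s)E)$. Then $\delta_s^{-1}\phi\,\delta_s$, for $0\le s\le1$, is a smooth structure preserving isotopy from the identity to $\phi$. Its generator lies in $\mathcal C$, so the germ of $\phi$ lies in $\mathcal P$.

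Hence $\mathcal P$ is $(k+1)$-jet determined.

It remains to consider the jet groupoid. The $(k+1)$-jets of germs that fix $x$ and normalize $\mathcal A$ form a closed Lie group $N$. Its elements near the identity have normalizing representatives on a fixed ball, depending continuously on the jet. In case (b) these are flows of $\mathcal C+\mathbb KE$. In case (a), $N$ is the group of automorphisms $\alpha$ of $L_x$ preserving the isotropy, and $\alpha$ is represented by $\Phi_t(x)\mapsto\Phi^\alpha_t(x)$, where $\Phi^\alpha$ is built from the $\alpha X_i$.

A normalizing map intertwines flows of $\mathcal A$. So, on a connected domain, it lies in $\mathcal P$ as soon as one of its germs does. Since $\mathcal P$ is closed, the isotropy group of $J^{k+1}\mathcal P$ is therefore closed in $N$. The maps $\Phi_t$ trivialize $J^{k+1}\mathcal P$ locally, so it is a closed Lie subgroupoid. ∎

### 4.4 Lemma B: Localization

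**Lemma B.** *Let $\mathfrak g$ be as in the global theorem. Suppose that its model is real, and that $\mathfrak g$ spans $T_xM\oplus T_yM$ for all $x\ne y$. Then there is a point $p$ every neighborhood of which contains the support of a nonzero element of $\mathfrak g$.*

### 4.5 The Global Theorem

**Step 1: the structure.** Apply Proposition 4.2 to $U\mapsto\overline{\mathfrak g|_U}$. Case (a) would make $\mathfrak g$ finite dimensional. So would a complex model, by Cauchy's estimates in a finite atlas and the Arzelà–Ascoli theorem. Hence the model is real. The local structures are determined by $\mathfrak g$ up to constant factors, so they glue to a $G$-invariant Cartan structure.

**Step 2: the covering.** The closure of $\mathfrak g$ in $L_x\times L_y$ projects onto both factors, by linear compactness. If either projection has a kernel, that kernel contains $\mathfrak c$, and $\mathfrak g$ spans $T_xM\oplus T_yM$. Otherwise the closure is the graph of a topological isomorphism, and we write $x\sim y$.

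This is a $G$-invariant equivalence relation. Distinct points of one chart $U$ are inequivalent, because $\mathcal C(U)\subset\overline{\mathfrak g|_U}$. So the classes are finite. Choose the fields in (1) to form a frame at each point of a class. The $\Phi_t$ then show that $M\to M'=M/\!\sim$ is a finite covering.

The image of $G$ in $\mathrm{Diff}(M')$ is closed and has Lie algebra $\mathfrak g$. We replace $M$ by $M'$, so that Lemma B applies.

**Step 3: commutators.** By Lemma B there is a chart $U$ as in Proposition 4.2(b) for which $N=G\cap\mathrm{Diff}_c(U)$ is nontrivial. A compactly supported $Z\in\mathcal C(U)$ is a limit on $U$ of fields $Z_j\in\mathfrak g$. For $g\in N$, the conjugates of $g$ by $\exp Z_j$ converge in $\mathrm{Diff}(M)$ to its conjugate by $\exp Z$. Hence these flows normalize $N$.

We use the classical double commutator argument (see [E]). Choose $g\in N$ and a ball $V\subset U$ with $g(V)\cap V=\emptyset$. If $a,b$ are flows as above supported in $V$, then
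$$[a,b]=[[a,g],b]\in N.$$
Differentiating gives $[Z,Z']\in\mathfrak g$ for all compactly supported $Z,Z'\in\mathcal C(V)$. By transitivity, every point has such a neighborhood $V$.

**Step 4: all exact fields.** The potentials whose fields lie in $\mathfrak g$ form a closed space. Let $\mu$ be a distribution annihilating it. By Step 3, $\mu$ is locally invariant under $\mathcal C$. So $\mu$ is smooth, and its value at a point is fixed by the isotropy.

In types W and K, the Euler field forces $\mu=0$. In type S, $\mu$ is an $\mathfrak{sl}_n$-invariant two-form with $n\ge3$, so again $\mu=0$.

In type H, $\mu$ is locally a constant multiple of $h\mapsto\int h\,|\omega^{n/2}|$. Replacing $\omega$ by $c\omega$ multiplies this functional by $c|c|^{n/2}$. If $\mu\ne0$, there is thus a unique normalization of the local forms for which the multiple is $1$. These glue to a global symplectic form with $\mu(1)\neq0$. But the potential $1$ defines the zero field, a contradiction.

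So $\mu=0$ in every case, and the Hahn–Banach theorem concludes the proof. ∎

## 5. Proofs of the Technical Lemmas

We prove Lemma A in three cases, and then Lemma B. We write $B_\rho$ for the ball of radius $\rho$ and $\|\cdot\|_j$ for the $C^j$-norm. The symbol $\lesssim$ denotes an inequality up to a constant, which may depend on the number of derivatives.

### 5.1 Lemma A for Types W and K

Choose a germ $X$ of $\mathcal A$ with $X-E=O(|x|^5)$. We linearize it following Sternberg [St].

On a small ball, the variational equations give $\|\exp(-tX)\|_j\lesssim e^{-t/2}$ for all $j$. Hence $(E-X)\circ\exp(-tX)$ is $O(e^{-5t/2})$ in every $C^j$. The linear map $\exp(tE)$ has norm at most $e^{2t}$. So the time derivative of $\exp(tE)\circ\exp(-tX)$ is integrable, and these maps converge as $t\to\infty$. The limit is tangent to the identity, preserves $\sigma$, and conjugates $X$ to $E$.

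We may therefore assume that $E\in\mathcal A(U)$ for a ball $U$. Let $Y\in\mathcal C$ be polynomial with $[E,Y]=mY$, and let $Z$ be a germ of $\mathcal A$ that agrees with $Y$ to high order. For large $t$, the field $e^{mt}\exp(-tE)^*Z$ lies in $\mathcal A(U)$, and it converges to $Y$. Such $Y$ span a dense subspace of $\mathcal C(U)$. ∎

### 5.2 The Nash–Moser Iteration: Real Types S and H

**Rescaling.** Each homogeneous polynomial field in $\mathcal C$ is the leading term of a germ of $\mathcal A$. We replace $\mathcal A$ by its pull-back under $x\mapsto rx$. Every element of $\mathcal C(B_3)$ is then a limit, as $r\to0$, of elements of the rescaled systems. All constants below are independent of small $r$.

**Smoothing operators.** In (1), take fields that converge to $\partial_1,\dots,\partial_n$ as $r\to0$. Put
$$a=2n+22,\qquad N=24a.$$
Choose $\chi\in C_c^\infty(B_{1/2})$ with integral one and vanishing moments of orders $1,\dots,N-1$. Following Gårding's device, define
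$$S_\epsilon Y=\int\chi(t)\,\Phi_{\epsilon t}^*Y\,dt.\tag{2}$$
For $1\le\rho\le2$, this maps $\mathcal A(B_\rho)$ to $\mathcal A(B_{\rho-\epsilon})$, and likewise for $\mathcal C$. It satisfies
$$\|S_\epsilon Y\|_j\lesssim\epsilon^{-j}\|Y\|_0,\qquad\|S_\epsilon Y-Y\|_j\lesssim\epsilon^N\|Y\|_{j+N}.\tag{3}$$
The first estimate follows from the substitution $y=\Phi_{\epsilon t}(x)$, and the second from Taylor's formula in $t$.

**Waves.** We complexify $\mathcal A$ and $\mathcal C$. For $\xi\ne0$, let $V_\xi=\xi^\perp$ in type S and $V_\xi=\mathbb RJ\xi$ in type H, where $J$ is the standard symplectic matrix. A **wave** of frequency $\xi$ is a field $ve^{i\xi\cdot x}$ with $v\in V_\xi$ and $|v|\le1$.

Let $R\in\mathcal C(B_\rho)$ have bounded derivatives. Take its potential by the radial homotopy formula, extend it to a compactly supported one in $(-\pi,\pi)^n$ by Seeley's extension operator, and expand in a Fourier series. This gives
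$$R=\sum_{\zeta\in\mathbb Z^n\setminus0}v_\zeta e^{i\zeta\cdot x},\qquad v_\zeta\in V_\zeta\otimes\mathbb C,\qquad|v_\zeta|\lesssim|\zeta|^{1-j}\|R\|_j\quad(j\ge0).\tag{4}$$

**Induction hypothesis $(\lambda,\rho)$.** Every wave with $|\xi|\le\lambda$ is within $\lambda^{-a}$ of an element of $\mathcal A(B_\rho)$ in the $C^0$-norm.

**Proposition 5.1.** *For large $\lambda$, hypothesis $(\lambda,\rho)$ implies $(\lambda^{5/4},\rho-\lambda^{-1/3})$, provided both radii lie in $[1,2]$.*

*Proof.* Each of the three steps shrinks the radius by $O(\lambda^{-1/2})$.

**Step 1: one derivative.** Apply $S_\epsilon$ with $\epsilon=\lambda^{-2}$. By (3), waves with $|\xi|\le\lambda$ are approximated in $C^1$ with error $O(\lambda^{2-a})$.

**Step 2: raising the frequency.** We claim that waves of frequency $|\zeta|\le\lambda^{3/2}$ are approximated in $C^0$ with error $O(\lambda^{7-a})$.

Assume $|\zeta|>\lambda$, and put $m=\lceil|\zeta|/\lambda\rceil$. Write
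$$\zeta=\xi+m\eta,\qquad\xi\perp\eta,\qquad|\xi|=\lambda/2,\qquad0<|\eta|\le\lambda.$$
In type H, choose $\xi$ in the plane of $\zeta$ and $J\zeta$. Then $w=\xi/|\xi|$ lies in $V_\eta$ in both types.

Put $T=m/|\xi|\le4\lambda^{-1/2}$ and consider the shear
$$Z_\theta=T\sin(\eta\cdot x+\theta)\,w.$$
Its flow is $\phi_t(x)=x+tZ_\theta(x)$. For $Y=ve^{i\xi\cdot x}$ and $\vartheta=\eta\cdot x+\theta$, we have
$$\phi_1^*Y=\big(v-T(\eta\cdot v)\cos\vartheta\;w\big)\,e^{i\xi\cdot x}e^{im\sin\vartheta}.$$
The function $(\cos\vartheta-1)e^{im(\sin\vartheta-\vartheta)}$ is the derivative of a periodic function. Therefore
$$\frac1{2\pi}\int_0^{2\pi}e^{-im\theta}\phi_1^*Y\,d\theta=b_m\big(v-T(\eta\cdot v)w\big)e^{i\zeta\cdot x}.\tag{5}$$
Here $b_m$ is the value at $m$ of the Bessel function of order $m$. It is positive and comparable to $m^{-1/3}$ [Wa, §8.2].

The map $v\mapsto v-T(\eta\cdot v)w$ is unipotent, with inverse of norm $O(\lambda^{1/2})$. It sends $V_\xi$ into $V_\zeta$, because (5) lies in $\mathcal C$. So every wave of frequency $\zeta$ is a multiple of a field (5) with $|v|\le1$, by a factor $O(\lambda)$.

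Now approximate $Y$ and $we^{i\eta\cdot x}$ by Step 1. This gives $\tilde Y\in\mathcal A$ and real fields $Z_\theta+e_\theta\in\mathcal A$, smooth in $\theta$, with $\|e_\theta\|_1\lesssim\lambda^{2-a}$.

The flow of $Z_\theta+e_\theta$ is $\phi_t\circ\psi_t$, where $\psi_t$ is generated by $\phi_t^*e_\theta$. The first and second derivatives of $\phi_t^{\pm1}$ are $O(\lambda^{1/2})$ and $O(\lambda^{3/2})$. Hence
$$\|\psi_1-\mathrm{id}\|_1\lesssim\lambda^{7/2-a},\qquad\|\phi_1^*Y\|_1\lesssim\lambda^2,$$
and so $\|\psi_1^*\phi_1^*\tilde Y-\phi_1^*Y\|_0\lesssim\lambda^{6-a}$. The fields $\psi_1^*\phi_1^*\tilde Y$ lie in $\mathcal A$. Inserting them in (5) proves the claim.

**Step 3: squaring the error.** Let $Y$ be a wave with $|\xi|\le\lambda^{5/4}$, and let $\tilde Y$ be its approximation from Step 2. With $\epsilon=\lambda^{-4/3}$, write
$$Y=S_\epsilon\tilde Y+R+(Y-S_\epsilon Y),\qquad R=S_\epsilon(Y-\tilde Y).$$
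The first term lies in $\mathcal A$. By (3), the last is $O(\lambda^{-N/12})=O(\lambda^{-2a})$, and $\|R\|_j\lesssim\lambda^{7-a+4j/3}$.

Expand $R$ by (4). Taking $j=N$ shows that the terms with $|\zeta|>\lambda^{3/2}$ sum to $O(\lambda^{-2a})$. Taking $j=0$ shows that the remaining coefficients have total size $O(\lambda^{7-a+3(n+1)/2})$. Approximate these remaining terms by Step 2. The total error is
$$O\big(\lambda^{14-2a+3(n+1)/2}\big)=O\big(\lambda^{-5a/4-1}\big),$$
which is less than $\lambda^{-5a/4}$ for large $\lambda$. ∎

Put $\lambda_{\nu+1}=\lambda_\nu^{5/4}$, with $\lambda_0$ so large that the proposition applies and $\sum\lambda_\nu^{-1/3}<1$. The waves with $|\xi|\le\lambda_0$ form a precompact set in $C^0(B_2)$. So hypothesis $(\lambda_0,2)$ holds once $r$ is small.

By induction, every wave $Y$ is a uniform limit of sections of $\mathcal A$ on a fixed ball of radius greater than one. By (3), $S_\epsilon Y\in\mathcal A(B_1)$ for small $\epsilon$, and hence $Y\in\mathcal A(B_1)$. By (4), $\mathcal A(B_1)=\mathcal C(B_1)$. ∎

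### 5.3 Lemma A for Complex Types S and H

Here Cauchy's estimates replace the smoothing operators, and polynomial shears replace waves, as in Andersén–Lempert theory [AL]. We rescale as before, but do not complexify. Let $|\cdot|_\rho$ be the supremum norm on $B_\rho$, for $1\le\rho\le2$. Let $\mathcal C_N$ be the homogeneous fields of degree $N$.

In type H, take $z_1,z_2$ to be conjugate coordinates. In both types, the fields
$$X_a=z_1^a\partial_2,\qquad Y_b=z_1^b\partial_1-bz_1^{b-1}z_2\partial_2$$
lie in $\mathcal C$ and satisfy $[Y_b,X_a]=(a+b)X_{a+b-1}$.

The compact group of unitary maps preserving $\sigma$ acts irreducibly on $\mathcal C_N$. With the $L^2$ product of the unit sphere, Schur orthogonality gives
$$Y=\dim\mathcal C_N\int\frac{\langle Y,gX_N\rangle}{\langle X_N,X_N\rangle}\,gX_N\,dg\qquad(Y\in\mathcal C_N).$$
Both $\dim\mathcal C_N$ and $\langle X_N,X_N\rangle^{-1}$ grow polynomially in $N$. So, for $N\ge3$, each $Y\in\mathcal C_N$ with $|Y|_\rho\le1$ is an average of brackets $c[Y',Y'']$. Here $0\le c\le N^C$, and $Y',Y''$ are homogeneous of degree at most $\lceil(N+1)/2\rceil$, with $|Y'|_\rho,|Y''|_\rho\le1$.

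Fix $\rho$ and $\delta=2^{-\nu}$. Let $e_i$ be the largest distance to $\mathcal A(B_{\rho-i\delta})$, in the norm $|\cdot|_{\rho-i\delta}$, of a field $Y\in\mathcal C_N$ with $N\le2^i+1$ and $|Y|_\rho\le1$. The bracket decomposition and Cauchy's estimates give
$$e_{i+1}\le C^{i+1}\delta^{-1}e_i,\qquad\text{so}\qquad e_{3\nu}\le e^{C'\nu^2}e_0.$$

Suppose that $e_0<\epsilon_\nu:=\exp(-(3/2)^\nu)$. Let $Y$ be homogeneous of degree at most two with $|Y|_\rho\le1$, and choose $\tilde Y\in\mathcal A(B_\rho)$ with $|Y-\tilde Y|_\rho<\epsilon_\nu$. The homogeneous parts of $Y-\tilde Y$ lie in $\mathcal C$ and have norm at most $\epsilon_\nu$. Approximate those of degree at most $8^\nu$, and discard the others. On $B_{\rho-3\nu\delta}$ the new error is at most
$$(8^\nu+1)e^{C'\nu^2}\epsilon_\nu^2+\epsilon_\nu\sum_{N>8^\nu}(1-\delta/2)^N=o(\epsilon_{\nu+1}).$$
Renormalizing $Y$ on the smaller ball costs a factor of at most four. So, for large $\nu$, we obtain $e_0<\epsilon_{\nu+1}$ at radius $\rho-3\nu2^{-\nu}$.

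Start at $\rho=2$ with a large $\nu$, and choose $r$ so small that the first inequality $e_0<\epsilon_\nu$ holds. In the limit, $\mathcal A(B_1)$ contains the fields of degree at most two. These generate all $\mathcal C_N$, which completes the proof of Lemma A. ∎

### 5.4 Proof of Lemma B

Define $S_\epsilon$ as in (2), using finitely many fields of $\mathfrak g$ that span $TM$. It has a smooth kernel, preserves $\mathfrak g$, tends to the identity, and enlarges supports by $O(\epsilon)$. This has two consequences:

- a smooth field that is a distributional limit of elements of $\mathfrak g$ lies in $\mathfrak g$;
- it suffices to find a nonzero distributional limit of elements of $\mathfrak g$ that is supported at one point.

**Step 1: the projection.** Fix a metric, and let $\Pi$ be the orthogonal projection of $L^2(TM)$ onto the closure $\mathcal H$ of $\mathfrak g$. We study $\Pi$ through its commutators, in the spirit of Beals [B].

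For $X\in\mathfrak g$, the operators $U_t=\exp(tX)^*$ preserve $\mathcal H$. So $U_t\Pi U_t^{-1}$ is the projection onto $\mathcal H$ that is orthogonal for a product $\langle m_t\cdot,\cdot\rangle$, where $m_t$ is a smooth family of bundle maps. Explicitly, it equals $(\Pi m_t\Pi)^{-1}\Pi m_t$, with the inverse taken on $\mathcal H$. Differentiating in the operator norm gives
$$[\mathcal L_X,\Pi]=\Pi\,\dot m_0\,(1-\Pi).$$
Thus the algebra generated by $\Pi$ and the smooth bundle maps is stable under every $[\mathcal L_X,\cdot]$. All iterated commutators of $\Pi$ with such derivatives are therefore bounded on $L^2$. In particular, $\Pi$ is bounded on each Sobolev space $H^k$, $k\ge0$, and it maps smooth fields into $\mathfrak g$.

Let $\kappa$ be the Schwartz kernel of $\Pi$, and write $\tilde X=(X,X)$ on $M\times M$. Kernels of bounded operators lie in $H^{-n}(M\times M)$, so
$$\tilde X_1\cdots\tilde X_k\,\kappa\in H^{-n}\qquad\text{for all }k\text{ and all }X_i\in\mathfrak g.\tag{6}$$

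**Step 2: the kernel.** Let $\ell=\operatorname{dist}(x,y)$. We claim that, for some finite dimensional $F\subset\mathfrak g$, the evaluation map $F\to T_xM\oplus T_yM$ has a right inverse of norm $O(\ell^{-3})$.

Away from the diagonal, this follows from the hypothesis and compactness. Near the diagonal, work in a model chart and let $F$ span $R^3$ everywhere. Given a unit vector $v$ at $y$, cubic Hermite interpolation of potentials gives a polynomial $Z\in\mathcal C$ with $Z(x)=0$, $Z(y)=v$ and coefficients $O(\ell^{-3})$. Choose $X\in F$ of norm $O(\ell^{-3})$ with the same 3-jet as $Z$ at $x$. Then $X(x)=0$ and $X(y)=v+O(\ell)$. Since $F$ spans $T_xM$, the claim follows.

Using the least-norm right inverse, each coordinate derivative on $M\times M$ can now be written as $\sum a_i\tilde X_i$ with $|\partial^\alpha a_i|\lesssim\ell^{-6(1+|\alpha|)}$. We substitute this repeatedly, cut off at distance comparable to $\ell$ from the diagonal, and apply (6) and the Sobolev embedding. The result is
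$$|\partial^\alpha\kappa(x,y)|\lesssim\ell^{-c(1+|\alpha|)},\tag{7}$$
with $c\ge1$ independent of $\alpha$. Put $\delta=1/(2c)$.

**Step 3: a concentrated sequence.** Since $\Pi$ has infinite rank, it is not Hilbert–Schmidt. So there are a model chart, a cut-off $\chi$ in it, a constant vector $v$, and $\xi_j\in\mathbb Z^n$ with $\lambda_j=|\xi_j|\to\infty$, such that
$$\|\Pi(\chi ve^{i\xi_j\cdot x})\|_{L^2}\ge\lambda_j^{-n}.$$
Split $\chi$ by a partition of unity at scale $\lambda_j^{-\delta}$, and take real or imaginary parts. For one of the resulting fields $f_j$, supported near a point $p_j$, the field $u_j=\Pi f_j\in\mathfrak g$ satisfies
$$\|u_j\|_{L^2}\gtrsim\lambda_j^{-2n}.\tag{8}$$
We may assume $p_j\to p$. From now on we drop the index $j$.

Call a sequence **negligible** if it is $O(\lambda^{-N})$ in every $C^k$, for every $N$. Call a sequence in $\mathfrak g$ **concentrated** if each of its $C^k$-norms grows at most polynomially in $\lambda$, and it is negligible outside a ball of radius $O(\lambda^{-\delta})$ around $p_j$.

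The sequence $u$ is concentrated. The polynomial bounds come from Step 1. At distance at least $\lambda^{-\delta}$ from the support of $f$, each integration by parts in $\int\kappa(x,y)f(y)\,dy$ gains a factor $\lambda^{c\delta-1}=\lambda^{-1/2}$, by (7).

**Step 4: moments.** Suppose that $\int\alpha(w)\,dx$ is not negligible, for some concentrated $w$ and some one-form $\alpha$ compactly supported in the chart. Along a subsequence, its absolute value is at least $\lambda^{-N}$ for some $N$.

Expand test forms at $p_j$ to order $k$. This gives $w=w'+O(\lambda^{C-k\delta})$ in the dual of $C^k$, where $w'$ is a distribution of order less than $k$ supported at $p_j$, and $C$ is independent of $k$.

If $k\delta>N+C$, the remainder is $o(\|w'\|)$. A subsequence of $w/\|w'\|$ then converges to a nonzero distribution supported at $p$, and the lemma follows.

**Step 5: a bracket with a large moment.** Assume instead that all these integrals are negligible. We show that $u$ is then negligible, contradicting (8). Write $\equiv$ for equality up to negligible terms.

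Brackets of concentrated sequences with each other, or with bounded sequences in $\mathfrak g$, are concentrated. A polynomial field of $\mathcal C$ agrees at $p_j$, to any prescribed order, with a bounded sequence in $\mathfrak g$. Each additional order of agreement gains a factor $\lambda^{-\delta}$. Therefore
$$\int\alpha([Du,D'u])\equiv0\tag{9}$$
whenever $D,D'$ are polynomials in Lie derivatives along polynomial fields of $\mathcal C$.

As $u$ is concentrated, we may take $\alpha$ polynomial and integrate by parts freely. By interpolation, it suffices to check negligibility in $L^2$.

*Type K.* Let $\alpha$ be the contact form, $h=\alpha(u)$, and $n=2m+1$. Then $\mathcal L_u\alpha=h_t\alpha$ and $\operatorname{div}u=(m+1)h_t$. Hence
$$\int\alpha([u,\partial_tu])=\int\big(u(h_t)-h_t^2\big)\equiv-(m+2)\int h_t^2.$$
So $h_t\equiv0$. Integration in $t$ gives $h\equiv0$.

*Type H.* The component of $u$ along $E$ is negligible. The rest has a Hamiltonian $h$ that is negligible outside the small ball. For such Hamiltonians $g$, the functional $\int x_1g\equiv-\frac12\int x_1^2\,\partial_1g$ has the form $\int\alpha(X_g)$. So (9) gives
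$$0\equiv\int x_1\{h,\{x_1,h\}\}\equiv\int\{x_1,h\}^2.$$
Again one partial derivative of $h$ is negligible, and hence so is $h$.

*Types W and S.* We use the identity
$$\int\alpha([v,v'])\equiv\int\big(\alpha(v)\operatorname{div}v'-\alpha(v')\operatorname{div}v-d\alpha(v,v')\big).$$
Take $\alpha=dx_k$, $v=u$ and $v'=\partial_ku$, and sum over $k$. The result is $-2\int(\operatorname{div}u)^2$, so $\operatorname{div}u\equiv0$. This settles $n=1$. It also gives $\int d\alpha(Du,D'u)\equiv0$ when $D,D'$ are built from translations and rotations.

If $n=2$, take $d\alpha=x_1\,dx_1\wedge dx_2$. Then
$$0\equiv\int d\alpha(u,\partial_2u)\equiv2\int x_1u_1\,\partial_2u_2\equiv-2\int x_1u_1\,\partial_1u_1\equiv\int u_1^2.$$
The same argument applies to $u_2$.

If $n\ge3$, take distinct indices $i,k,l$, and sum over their cyclic permutations:
$$D=\sum_{\rm cyc}\mathcal L_{x_i\partial_k-x_k\partial_i}\,\partial_l.$$
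The second order terms cancel, leaving $Du=-\sum_{\rm cyc}(\partial_lu_i\,\partial_k-\partial_lu_k\,\partial_i)$. This is minus the curl of $u$ in these three variables. Moreover,
$$0\equiv\sum_{\rm cyc}\int(dx_i\wedge dx_k)(\partial_lu,Du)=-\int|Du|^2.$$
So the divergence and all curls of $u$ are negligible. Hence $\nabla u\equiv0$, and $u\equiv0$.

In every type this contradicts (8), which proves Lemma B. ∎
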